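# The Fujishige–Wolfe algorithm takes exponential time, even for minimum cuts

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fujishige–Wolfe algorithm minimizes a submodular function by running Wolfe's minimum-norm-point method on its base polytope. Whether it runs in polynomial time has been open since it was proposed in the 1980s. We show that it needs $2^{\Omega(N)}$ iterations on the cut function of a network with $N$ nodes and capacities of polynomial bit length. The bound holds for every starting vertex and every way of breaking ties, and the base polytope is just a box. A second construction gives an exponential lower bound for the fully corrective Frank–Wolfe method, which never discards a vertex. In contrast, for every finite point set in $\mathbb R^D$ and every starting point in it, a suitable polynomial-time insertion rule makes Wolfe's method stop within $2D$ major cycles.

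## 1. Introduction

Let $f$ be a submodular function on a set $\Omega$ of size $N$, with $f(\emptyset)=0$. Its base polytope is

$$B(f)=\{z\in\mathbb R^\Omega:\ z(X)\le f(X)\text{ for all }X\subseteq\Omega,\ z(\Omega)=f(\Omega)\},$$

where $z(X)=\sum_{i\in X}z_i$. Fujishige [9] showed that the negative coordinates of the minimum-norm point of $B(f)$ form a minimizer of $f$.

The *Fujishige–Wolfe algorithm* computes this point by Wolfe's method [18]. It starts at a vertex of $B(f)$. In each major cycle it sorts the coordinates of the current point $z$, uses the greedy algorithm to find a vertex minimizing $\langle z,\cdot\rangle$, and inserts that vertex. This choice of vertex is called the *linopt* rule.

Strongly polynomial algorithms for submodular minimization are known; see [8] for a recent one. Nevertheless, the Fujishige–Wolfe algorithm has long been a method of choice in practice [1, 4, 10].

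### Previous results

**Upper bounds.** Let $f$ be integer valued, and let $F$ be the largest absolute marginal value of an element. Chakrabarty, Jain and Kothari [4] proved that the algorithm finds a minimizer in $O(N^4F^2)$ iterations. In their experiments on cut functions of paths, the number of iterations did not grow with $F$.

Linear convergence, at a rate depending on the geometry of the polytope, is known for Wolfe's method and its fully corrective relatives [15, 19]. Dadush, Végh and Zambelli [5] obtained polynomial algorithms by combining such methods with rescaling or with a combinatorial outer loop.

**Lower bounds.** De Loera, Haddock and Rademacher [6] proved that Wolfe's method is exponential with the *minnorm* insertion rule. Disser and Mosis [7] proved the same for linopt and several other rules, by simulating the simplex method. Both papers use specially constructed point sets and prescribed starts, and neither covers base polytopes.

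Disser and Mosis close with two open problems.

1. Is there an insertion rule with polynomially many major cycles?
2. Does linopt need superpolynomially many major cycles on some base polytopes?

As they note, a positive answer to the second would be the first lower bound for the Fujishige–Wolfe algorithm.

### New results

A *path network* is a union of internally disjoint directed $s$–$t$ paths, each with at most three arcs, with positive integer capacities. Its *cut function*, defined on sets of inner nodes, is

$$f(X)=\operatorname{cap}(\{s\}\cup X)-\operatorname{cap}(\{s\}),$$

where $\operatorname{cap}$ is the total capacity of the outgoing arcs.

Implementations often stop early and round the current point. To cover this, call $X$ a *level set* of $z$ if $z_i\le z_j$ whenever $i\in X$ and $j\notin X$. The rounding rules of [9] and [4] both return level sets. All algorithms below use exact arithmetic.

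**Theorem 1.** For every $n\ge2$ there is a path network with $16n+12$ inner nodes and capacities of $O(n^2\log n)$ bits whose cut function has the following property. From every starting vertex, and however ties are broken, the Fujishige–Wolfe algorithm performs more than $(3^n-1)/2$ major cycles. During the first $(3^n-1)/2$ of them, no level set of any iterate is a minimizer.

This answers the second problem of [7]. The proof shows that Wolfe's original method is exponential, from every starting vertex, on an axis-parallel box.

One might hope to avoid this by never deleting vertices. The *fully corrective Frank–Wolfe method* adds the greedy vertex and then minimizes the norm over the convex hull of all vertices found so far. It is the dual form of Bach's simplicial method [1, 19].

**Theorem 2.** For every $n\ge2$ there is a path network with $2n+2$ numbered inner nodes and $F<2\cdot4^n$ with the following property. Start at the greedy vertex of the numbering, and break ties in sorting by the numbering. Then the Fujishige–Wolfe algorithm and the fully corrective Frank–Wolfe method both insert exactly $2^{n-1}$ vertices. No level set of any iterate before the last is a minimizer.

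Here the number of iterations is $\Omega(\sqrt F)$, while $N=O(\log F)$. So the factor $F^2$ in [4] cannot be replaced by $F^{o(1)}$. Unlike Theorem 1, Theorem 2 uses the stated tie-breaking rule.

Our last result concerns the first problem of [7].

**Theorem 3.** Let $\mathcal A\subset\mathbb R^D$ be finite.

- **(a)** From every starting point $p\in\mathcal A$, some sequence of insertions makes Wolfe's method stop within $2D$ major cycles. For an explicitly given rational $\mathcal A$, such a sequence can be computed in polynomial time.
- **(b)** From every starting corral, some sequence of insertions makes it stop within $(4D+4)^{\log_2(4D+4)}$ major cycles.

Part (a) answers the first problem for the standard initialization at a single point. The rule solves convex quadratic programs to make its choices, so it is a Hirsch-type statement and not a faster algorithm. Part (b) shows that Wolfe's method has no exponential lower bound valid for all rules. Such a bound does hold for the active-set method in convex quadratic maximization [2].

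We do not prove a polynomial bound from arbitrary corrals. By [7], that would give monotone simplex paths of polynomial length in all bounded nondegenerate linear programs.

### The idea of Theorem 1

We group the coordinates of a box into levels of four, with each level much longer than the previous one. The vertices in the corral that belong to a level partition its four coordinates into two pairs.

After an insertion at a lower level, the current point has one positive and one negative coordinate in each pair. The next greedy vertex therefore uses one coordinate from each pair, and it expels both old vertices. A second insertion completes a new partition. Only then can the lower levels move again. The partitions $\{12,34\}$ and $\{13,24\}$ keep replacing each other, and the levels act as a ternary counter.

Recursive counters go back to Klee and Minty [13]. The use of long coordinates as penalties in Wolfe's method appears in [7].

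## 2. Preliminaries

### 2.1 Wolfe's method

Let $\mathcal A$ be a finite point set, such as the vertex set of a polytope. The *affine minimizer* $w_S$ of $S\subseteq\mathcal A$ is the minimum-norm point of its affine hull. A *corral* is an affinely independent set $S$ such that all barycentric coordinates, or *weights*, of $w_S$ are positive. The norm of a corral is $\|w_S\|$. A point $v$ is *improving* at $w$ if $\langle w,v-w\rangle<0$.

At a corral $S$, the method stops if no point is improving at $w_S$. Otherwise it performs a *major cycle*:

1. Add an improving point, with weight zero, to the working set $S$.
2. While the working set is not a corral, move the current point along the segment to its affine minimizer as far as the weights stay nonnegative. Then delete a point of weight zero.
3. Move to the affine minimizer of the resulting corral.

Our proofs also apply if step 2 deletes all points of weight zero. We use two standard facts [18, 6].

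**(W1)** A point $w\in\operatorname{aff}S$ equals $w_S$ if and only if $\langle w,v-w\rangle=0$ for all $v\in S$. A point $w\in\operatorname{conv}S$ is the unique minimum-norm point of $\operatorname{conv}S$ if and only if no point of $S$ is improving at $w$.

**(W2)** All working sets are affinely independent, and each major cycle ends at a corral of strictly smaller norm. In particular, the point inserted in a major cycle is not deleted in that cycle.

### 2.2 Boxes

Let $I$ be a set of $d$ coordinates. For $a_i>0$ and $0<\theta_i<a_i^2$, put

$$P=\prod_{i\in I}\Big[-\frac{\theta_i}{a_i},\ a_i-\frac{\theta_i}{a_i}\Big].$$

The minimum-norm point of $P$ is the origin. We describe a point $w$ by the vectors $x$ and $y$ defined by

$$y_i=a_iw_i=a_i^2x_i-\theta_i. \tag{1}$$

The box is $x\in[0,1]^I$. Let $p(U)$ be the vertex whose $x$-vector is the indicator vector of $U\subseteq I$. We usually identify $p(U)$ with $U$. If $w$ is an affine combination of vertices with weights $\lambda_U$, then

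$$x_i=\sum_{U\ni i}\lambda_U,\qquad \langle w,\,p(U)-p(\emptyset)\rangle=y(U). \tag{2}$$

So the linopt rule chooses a set $V$ with

$$\{i:y_i<0\}\subseteq V\subseteq\{i:y_i\le0\}. \tag{3}$$

### 2.3 Boxes as base polytopes

**Lemma 4.** Let $P=\prod_{i\in I}[-l_i,u_i]$, where all $l_i,u_i$ are positive integers. There is a path network with $2d+2$ inner nodes and cut function $f$, together with an affine bijection $w\mapsto z$ from $P$ to $B(f)$, such that:

- **(a)** the bijection identifies the runs of Wolfe's method with linopt on $P$ and on $B(f)$, and likewise the runs of the fully corrective method;
- **(b)** if $\|w\|_\infty>1$, then no level set of $z$ minimizes $f$.

*Proof.* For each $i$ take a path $s\to i^+\to i^-\to t$ with capacities $l_i,\ l_i+u_i,\ l_i$. Add a path $s\to q\to t$ with capacities $2,1$, and a path $s\to q'\to t$ with capacities $1,2$.

The function $f$ is a sum over the paths. Path $i$ contributes $u_i$ if $X$ contains $i^+$ but not $i^-$. It contributes $l_i$ if $X$ contains $i^-$ but not $i^+$, and zero otherwise. The nodes $q$ and $q'$ contribute $-1$ and $+1$ when they lie in $X$. Hence $B(f)$ consists of the vectors

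$$z_{i^+}=w_i,\qquad z_{i^-}=-w_i,\qquad z_q=-1,\qquad z_{q'}=1\qquad(w\in P).$$

Corresponding points satisfy $\langle z,z'\rangle=2\langle w,w'\rangle+2$. This proves (a).

A minimizer of $f$ contains $q$, omits $q'$, and separates no pair $\{i^+,i^-\}$. A level set that contains $q$ and omits $q'$ separates every pair with $|w_i|>1$. This proves (b). ∎

Scaling a box by a positive factor does not change the runs of either method.

## 3. Proof of Theorem 1

### 3.1 The box

Fix $n$ and put

$$K=2n+1,\qquad d=4K+1,\qquad L=100\cdot d!,\qquad A_k=L^{K+k}\quad(1\le k\le K).$$

There is one coordinate $0$ of *level* $0$. For each $1\le k\le K$ there are four coordinates $(k,1),\dots,(k,4)$ of level $k$. Set

$$a_0=6,\quad\theta_0=18,\qquad a_{k,r}=A_k,\quad\theta_{k,r}=r.$$

Thus

$$P=[-3,3]\times\prod_{k=1}^K\prod_{r=1}^4\Big[-\frac r{A_k},\ A_k-\frac r{A_k}\Big].$$

**Proposition 5.** In every run of Wolfe's method with linopt on $P$, from any vertex, the current point still has norm greater than $2$ after $(3^n-1)/2$ major cycles.

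This implies Theorem 1. Multiply $P$ by $A_K$. The endpoints become nonzero integers of absolute value at most $L^{4K}$, so they have $O(n^2\log n)$ bits. The iterates in question then have norm greater than $2A_K>\sqrt d$, and hence $\|w\|_\infty>1$. Now apply Lemma 4, noting that $2d+2=16n+12$.

The *level* of a vertex $U$ is the largest level of an element of $U$, and $\emptyset$ has level $0$. We write a vertex of level $k\ge1$ as $W\cup T$. Here $W$ is its part below level $k$, and its *trace* $T$ is its part in level $k$. When $k$ is clear, we identify traces with subsets of $\{1,2,3,4\}$ and write, for example, $24$ for $\{2,4\}$.

### 3.2 The first two cycles

Reflection of coordinate $0$ is a symmetry of $P$. It maps runs to runs and preserves levels.

**Lemma 6.** After reflecting coordinate $0$ if necessary, every run reaches within two major cycles a corral of the following form. It contains $\emptyset$. All its other members have level $K$, except possibly for one member $E$, which contains $0$ and has level between $1$ and $K-1$.

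*Proof.* Suppose the run starts at $U$. By (3), it inserts the complement $\bar U$. The weight of $\bar U$ in the affine minimizer of $\{U,\bar U\}$ is

$$\mu=\frac{\langle p(U),p(U)-p(\bar U)\rangle}{\|p(U)-p(\bar U)\|^2}
=\frac{\sum_{i\in U}(a_i^2-\theta_i)+\sum_{i\notin U}\theta_i}{\sum_i a_i^2}\in(0,1).$$

So the next corral is $\{U,\bar U\}$. The weight of $U$ is given by the same formula with the two sets exchanged. Rename them so that $\bar U$ has level $K$. If $U\subseteq\{0\}$, reflect so that $U=\emptyset$, and we are done.

Otherwise both sets have positive level. Then both weights are at least $A_1^2/(2dA_K^2)=L^{2-2K}/(2d)$. Every coordinate lies in one of the two sets, so (1) gives

$$y_i\ge L^4/(2d)-4>0\qquad\text{for all }i\ne0.$$

The next inserted vertex is therefore a subset of $\{0\}$. Reflect so that it is $\emptyset$. The resulting corral contains $\emptyset$ and is contained in $\{\emptyset,U,\bar U\}$.

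Finally, suppose that $U$ has level less than $K$. Then $\mu\le dA_{K-1}^2/A_K^2<1/2$. Since linopt chose $\emptyset$, we had $y_0\ge0$, that is, $x_0\ge1/2$. Hence $0\in U$. ∎

### 3.3 Separation of scales

The next lemma is a case of the classical fact that weighted least-squares solutions are bounded independently of the weights. The argument is that of [3].

**Lemma 7.** At the affine minimizer of any set $S$ of vertices with $\emptyset\in S$, we have $\|y\|_\infty\le18\,d!$.

*Proof.* The affine minimizer is the orthogonal projection of $p(\emptyset)$ onto the orthogonal complement of the vectors $p(U)-p(\emptyset)$, $U\in S$. Equivalently, $y$ minimizes $\sum_i(y_i+\theta_i)^2/a_i^2$ over the subspace

$$Y=\{y:\ y(U)=0\text{ for all }U\in S\}.$$

We may assume $Y\ne\{0\}$. Let the columns of $Z$ be a basis of $Y$, and let $\Delta=\operatorname{diag}(a_i^{-2})$. Then $y=Z\xi$, where $Z^\top\Delta Z\xi=-Z^\top\Delta\theta$. Cramer's rule and the Cauchy–Binet formula give

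$$\xi=\frac{\sum_J\pi_J\,(-Z_J^{-1}\theta_J)}{\sum_J\pi_J},\qquad \pi_J=\det(Z_J)^2\prod_{i\in J}a_i^{-2}.$$

Here $J$ ranges over the sets of rows for which $Z_J$ is square and nonsingular.

Thus $y$ is a convex combination of points $y^J$, where $y^J$ is the unique point of $Y$ that agrees with $-\theta$ on $J$. Each $y^J$ solves a nonsingular $d\times d$ system with a $0/1$ matrix and right-hand sides of absolute value at most $18$. By Cramer's rule, $\|y^J\|_\infty\le18\,d!$. ∎

For a member $U$ of the working set of level $k\ge1$, define its *scaled weight* $m_U=A_k^2\lambda_U$.

**Lemma 8.** Let $S$ be a corral with $\emptyset\in S$ and $\{0\}\notin S$. The following hold at $w_S$. They also hold at every moment of a major cycle from $S$ that inserts a vertex $V\ne\{0\}$.

- **(a)** Every member $U$ of $S$ that is still in the working set satisfies $y(U)=0$. The inserted vertex satisfies $y(V)\le0$.
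- **(b)** The vertex $\emptyset$ has positive weight, and $y_0\le-17$.
- **(c)** For every coordinate $(k,r)$,

$$y_{k,r}=-r+\sum_{\substack{U\text{ of level }k\\ (k,r)\in U}}m_U+e_{k,r},\qquad 0\le e_{k,r}\le\tfrac1{10}. \tag{4}$$

*Proof.* Consider any moment at which $\emptyset$ has not yet been deleted. The current point is a convex combination of $w_S$ and the affine minimizers of the working sets used so far in this cycle. Each of those working sets contains the present one.

By (W1) and (2), each of their affine minimizers satisfies $y(U)=0$ for all present members $U$, including $V$. At $w_S$ we have $y(U)=0$ for $U\in S$, and $y(V)<0$. This proves (a).

By Lemma 7 and convexity, $\|y\|_\infty\le18\,d!$. Hence $x_i\le36\,d!/a_i^2$. For $0\le k<K$, every member of level greater than $k$ contains a coordinate of level greater than $k$. Since the weights are nonnegative, these members have total weight at most

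$$36\,d\cdot d!/A_{k+1}^2 .$$

For $k\ge1$, their contribution $e_{k,r}$ to $y_{k,r}$ is therefore at most $36\,d\cdot d!/L^2<1/10$. Also $e_{K,r}=0$. This proves (c).

For $k=0$ the bound is less than $1/100$. As $\{0\}$ is not a member, we get $\lambda_\emptyset>99/100$ and $y_0=36x_0-18\le-17$. In particular $\emptyset$ is never deleted, so the argument applies throughout the cycle. ∎

We record four consequences, valid in the setting of Lemma 8. Let $U=W\cup T$ be a member of level $k\ge1$ with $y(U)=0$. Suppose that $T$ is disjoint from the traces of all other members of level $k$. Put $\beta=-y(W)=y(T)$, and let $\operatorname{avg}T$ be the mean of the numbers in $T$. Summing (4) over $T$ and substituting back gives

$$m_U\ge\operatorname{avg}T+\frac\beta{|T|}-\frac1{10},\qquad
\Big|\,y_{k,r}-\Big(\operatorname{avg}T-r+\frac\beta{|T|}\Big)\Big|\le\frac1{10}\quad(r\in T).$$

Therefore:

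- **(C1)** If $\beta\ge0$, then $U$ has positive weight.
- **(C2)** If $\beta\ge17$, then $y$ is positive on $T$, because $17/4-3-1/10>0$.
- **(C3)** If $\beta=0$ and $T\in\{1234,12,34,13,24\}$, then $y$ is positive on the smaller half of the numbers in $T$ and negative on the larger half.

Directly from (4):

- **(C4)** If $r$ lies in the trace of no member of level $k$, then $y_{k,r}<0$.

### 3.4 The counter

Consider the corral of Lemma 6. If it has an exceptional member $E$ of level at most $n$, let $\ell$ be that level. Otherwise let $\ell=0$. Put $h=\ell+n<K$.

The corral has no member with level in $\{\ell+1,\dots,h\}$. These $n$ levels will form the counter. We make no assumption about members of level greater than $h$.

If $\ell=0$, put $Q_\ell=\{0\}$. If $\ell>0$, let $Q_\ell$ consist of all coordinates of level at most $\ell$ except those in the trace of $E$. In both cases $0\in Q_\ell$.

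Call a corral $S$ *regular* if it satisfies the following two conditions.

1. Its members of level at most $\ell$ are exactly $\emptyset$ and, if $\ell>0$, the vertex $E$.
2. Each level $k=\ell+1,\dots,h$ is in one of the four states in the table below.

The table also defines a subset $R_k$ of level $k$, and we put $Q_k=Q_{k-1}\cup R_k$. The symbol $\Pi$ stands for one of the partitions $\{1234\}$, $\{12,34\}$, $\{13,24\}$.

| State | Members of $S$ of level $k$ | $R_k$ | Digit |
|---|---|---|---|
| stale | $W\cup T$ for $T\in\Pi$, where $W\in S$ has level less than $k$ | $24$ if $\Pi=\{12,34\}$, otherwise $34$ | 0 |
| empty | none | $1234$ | 1 |
| half | one vertex $Q_{k-1}\cup T$, with $T\in\{34,24\}$ | the complement of $T$ | 1 |
| full | $Q_{k-1}\cup T$ for $T\in\Pi$ | $\emptyset$ | 2 |

The corral of Lemma 6 is regular, with all $n$ levels empty.

**Lemma 9.** Let $S$ be regular and let $\ell\le k\le h$. Consider either the point $w_S$, or any moment of a major cycle from $S$ that inserts a vertex of level greater than $k$. Then all members of $S$ of level at most $k$ have positive weight. Moreover, $y$ is negative on $Q_k$ and positive on all other coordinates of level at most $k$.

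*Proof.* It suffices to treat the moments at which no member of level at most $k$ has yet been deleted. Positivity of the weights then shows that no such deletion occurs. We proceed upward through the levels.

Level $0$ is covered by Lemma 8(b). Suppose $\ell>0$. The coordinates of levels $1,\dots,\ell-1$ are negative by (C4). Write $E=W\cup T$. The set $W$ contains $0$ and consists of negative coordinates, so $-y(W)\ge17$. Now (C1), (C2) and (C4) give the assertion at level $\ell$.

Let $\ell<j\le k$, and assume the assertion below level $j$. Then

$$-y(Q_{j-1})\ge-y_0\ge17. \tag{5}$$

If level $j$ is empty, half or full, the assertion follows from (5), (C1), (C2) and (C4).

If level $j$ is stale, then $y(W)=0$ by Lemma 8(a), so (C1) and (C3) apply. The union of the larger halves of the blocks of $\Pi$ is exactly the set $R_j$ in the table. ∎

The *value* of a regular corral is the number whose ternary digits are those of levels $\ell+1,\dots,h$, with level $h$ least significant.

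**Lemma 10.** Let $S$ be a regular corral in which not all levels are full. Then the next corral is regular, and its value is either the same or larger by one.

*Proof.* Since $y_0\le-17$, the point $w_S$ is not optimal, so some vertex $V$ is inserted. By Lemma 9 and (3), the part of $V$ in levels at most $h$ is exactly $Q_h$, however ties are broken.

If $V$ has level greater than $h$, Lemma 9 shows that the members of level at most $h$ do not change. The next corral is then regular with the same value.

Otherwise $V=Q_h$. Let $k\le h$ be the largest level of the counter that is not full. Then $V=Q_k=Q_{k-1}\cup R_k$, and $V$ has level $k$. By (W2), $V$ belongs to the next corral.

*Levels below $k$ do not change.* This is Lemma 9 applied to $k-1$. That lemma also gives $-y(Q_{k-1})\ge17$ throughout the cycle.

*Each level $j$ with $k<j\le h$ changes from full to stale.* We have $Q_{j-1}=V$, so the members of level $j$ are the sets $V\cup T$ with $T\in\Pi$. By Lemma 8(a), $-y(V)\ge0$ throughout the cycle. By (C1), none of these members is deleted. Since $V$ is a member of the next corral, the level becomes stale.

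*The digit of level $k$ increases by one.* There are three cases.

If level $k$ was empty, then $V=Q_{k-1}\cup1234$, and the level becomes full.

If it was half, then the trace of its old member is complementary to that of $V$. The old member survives by (C1), and the level becomes full.

If it was stale, then $R_k\in\{34,24\}$, and $R_k$ meets every block of $\Pi$. We claim that all old members of level $k$ are deleted. At the new corral $y(V)=0$, and therefore

$$y(R_k)=-y(Q_{k-1})\ge17. \tag{6}$$

Suppose that some old member survives. Every survivor $U=W\cup T$ satisfies $y(U)=y(W)=0$, and so $y(T)=0$. Since $T$ meets $R_k$, summing (4) over $T$ gives

$$m_U+m_V\le\sum_{r\in T}r\le10.$$

In particular $m_V\le10$. Each $r\in R_k$ lies in the trace of at most one survivor. So (4) gives $y_{k,r}\le10-r+1/10$ for both $r\in R_k$. Hence

$$y(R_k)\le20-6+\tfrac15<17,$$

which contradicts (6). Thus $V$ is the only remaining member of level $k$, and the level becomes half.

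In every case the digit of level $k$ increases by one, and all less significant digits change from $2$ to $0$. The value increases by one. ∎

*Proof of Proposition 5.* The corral of Lemma 6 has value $(11\cdots1)_3=(3^n-1)/2$. All levels are full only at value $3^n-1$. By Lemma 10, the run performs at least $(3^n-1)/2$ further major cycles, each ending at a regular corral.

At every regular corral, $\|w\|\ge|y_0|/6\ge17/6>2$. By (W2), the same bound holds at all earlier corrals. ∎

This completes the proof of Theorem 1.

## 4. Proof of Theorem 2

Take $I=\{1,\dots,n\}$ and $a_k=\theta_k=4^k$, so that

$$P=\prod_{k=1}^n[-1,\ 4^k-1].$$

Apply Lemma 4 to $2P$, and number the nodes so that each $i^+$ precedes $i^-$. Then $F<2\cdot4^n$.

We work in $x$-coordinates, so that vertices are bit strings. We order them as binary numbers, with the first bit most significant. The run starts at $\mathbf 1=1\cdots1$. By the tie-breaking rule, bit $k$ of the inserted vertex is $1$ exactly when $y_k\le0$. The first inserted vertex is $\mathbf 0=0\cdots0$.

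We show that both methods then insert all strings from $1\cdots10$ down to $10\cdots0$, in decreasing order, and stop.

### The iterates

Fix a string $c\ne\mathbf 1$ with $c_1=1$. Define

$$Z=\{j:c_j=0\},\qquad r=\min Z\ge2,\qquad H_c=\{\mathbf 0\}\cup\{u:u>c\}.$$

For $r\le k\le n$ define a vertex $u^k$ as follows.

- If $k\in Z$, let $u^k=(c_1,\dots,c_{k-1},1,0,\dots,0)$.
- If $k\notin Z$, let $u^k=u^j+e_k$, where $j$ is the largest element of $Z$ below $k$ and $e_k$ is the $k$th unit vector.

In both cases $u^k>c$, the last $1$ of $u^k$ is in position $k$, and $u^k$ has exactly one $1$ in $Z$. Put $S_c=\{\mathbf 0,u^r,\dots,u^n\}$.

The next proof uses the familiar cover inequalities for lexicographically ordered $0/1$ vectors; compare [16].

**Lemma 11.** The set $S_c$ is a corral, and its affine minimizer is the minimum-norm point of $\operatorname{conv}H_c$. At this point $w_1<-5/9$, and the next inserted vertex is $c$. The point also satisfies

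$$x_1<1,\qquad 4^{-j}\le x_j\le\tfrac43\,4^{-j}\quad(r\le j\le n). \tag{7}$$

*Proof.* Let $\sigma_1=\sum_{j\in Z}a_j^{-1}$ and $\sigma_2=\sum_{j\in Z}a_j^{-2}$. Put

$$\beta=\frac{\sum_{i<r}a_i(1-a_i\sigma_1)}{1+\sigma_2\sum_{i<r}a_i^2},\qquad \tau=\sigma_1+\beta\sigma_2 .$$

For $i<r$ we have $a_i\sigma_1<1/3$. Hence $0<\beta<\sum_{i<r}a_i<a_r/3$. Define

$$x_j=\begin{cases}\tau&j<r,\\ a_j^{-1}+\beta a_j^{-2}&j\in Z,\\ a_j^{-1}&j>r,\ j\notin Z.\end{cases}$$

The bounds on $x_j$ in (7) follow from $0<\beta<a_r/3$. Also $\tau=\sum_{j\in Z}x_j<\frac{16}9\,4^{-r}$. Thus $x_1<1$, and $w_i=a_i\tau-1<-5/9$ for $i<r$.

By (1), $y_j=\beta$ for $j\in Z$, and $y_j=0$ for the other $j\ge r$. So the vertex chosen at this point is $c$.

The definition of $\beta$ gives $\sum_{i<r}y_i=-\beta$, and therefore $\langle y,x\rangle=0$. Every $u>c$ has a $1$ in each position below $r$ and at least one $1$ in $Z$. Hence

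$$\langle y,u\rangle=\beta\Big(\sum_{j\in Z}u_j-1\Big)\ge0,$$

with equality for each $u^k$. Since $\langle w,p(u)-w\rangle=\langle y,u-x\rangle$, this quantity is nonnegative on $H_c$ and zero on $S_c$. By (W1), it remains to show that $S_c$ is affinely independent and that $x$ has positive weights in it.

The vectors $u^r,\dots,u^n$ are linearly independent, because their last ones are in different positions. They therefore form a basis of the $(n-r+1)$-dimensional subspace

$$x_1=\dots=x_{r-1}=\sum_{j\in Z}x_j,$$

which contains our point. Write $x=\sum_k\lambda_ku^k$. Condition (7) implies

$$x_k>\sum_{j>k}x_j\qquad(k\ge r). \tag{8}$$

We have $\lambda_k=x_k-\sum_{j>k}\lambda_ju^j_k$. Downward induction using (8) gives $0<\lambda_k\le x_k$. Finally, the weight of $\mathbf 0$ is $1-x_1>0$. ∎

### The transitions

For $c=1\cdots10$ we have $S_c=H_c=\{\mathbf 0,\mathbf 1\}$. This is the state of both methods after the first insertion.

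Suppose that Wolfe's method is at $S_c$, and that the fully corrective method has generated $H_c$. By Lemma 11 they are at the same point, and both insert $c$. Let $k$ be the position of the last $1$ of $c$.

First assume $k\ge2$, and let

$$c'=c-1=(c_1,\dots,c_{k-1},0,1,\dots,1).$$

The fully corrective method has now generated $H_{c'}$. For Wolfe's method, compare the vertices $u^j$ defined from $c$ and from $c'$. They agree for $j<k$. For $j>k$ both equal $c+e_j$. For $j=k$, the vertex defined from $c'$ is $c$.

If $k=r-1$, it follows that $S_{c'}=S_c\cup\{c\}$. This is a corral, so nothing is deleted.

Otherwise $k>r$, and $S_{c'}=(S_c\cup\{c\})\setminus\{u^k\}$. Since $S_{c'}\subseteq S_c\cup\{c\}\subseteq H_{c'}$, Lemma 11 shows that the minimum-norm point of the simplex spanned by $S_c\cup\{c\}$ lies on a proper face. So $S_c\cup\{c\}$ is not a corral, and a deletion occurs.

The affine hull of $S_c\cup\{c\}$ is the subspace $x_1=\dots=x_{r-1}$. Its affine minimizer has

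$$x_j=4^{-j}\quad(j\ge r),\qquad x_1=\frac{\sum_{i<r}a_i}{\sum_{i<r}a_i^2}<1.$$

Thus (7) and (8) hold along the whole first segment of the major cycle. On this segment, $\mathbf 0$ has weight $1-x_1>0$. For each $j\ge r$, the members whose last $1$ is in position $j$ have total weight at least $x_j-\sum_{i>j}x_i>0$. For $j\ne k$, the only such member is $u^j$. The vertex $c$ is not deleted, by (W2). So the deleted vertex is $u^k$, and the cycle ends at the corral $S_{c'}$.

Finally let $k=1$, so that $c=10\cdots0$. Then $S_c\cup\{c\}$ consists of $\mathbf 0$ and, for each position, one vertex whose last $1$ is in that position. The point $w=0$ has $x_j=4^{-j}$ for all $j$. The downward induction above shows that all its weights are positive. So both methods reach the origin and stop.

The number of insertions is $1+(2^{n-1}-1)=2^{n-1}$. Every iterate before the last has $|w_1|>5/9$ in $P$, and hence $|w_1|>1$ in $2P$. Lemma 4(b) completes the proof. ∎

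## 5. Proof of Theorem 3

For nonempty $G\subseteq\mathcal A$, let $\rho(G)$ be the minimum norm on $\operatorname{conv}G$. A corral contained in $G$ is *optimal for $G$* if its norm is $\rho(G)$. We write $G+a$ and $G-a$ for adding and removing a point.

### Part (a)

Put $m(U)=\rho(U+p)$. Call $U\subseteq\mathcal A-p$ *irredundant* if $m(U-b)>m(U)$ for all $b\in U$.

There is an irredundant set $T$ with $|T|\le D$ and $m(T)=\rho(\mathcal A)$. If $p$ is the optimum, take $T=\emptyset$. Otherwise follow the ray from $p$ through the optimum to its last point in $\operatorname{conv}\mathcal A$. That point lies in a proper face, so it is a convex combination of at most $D$ points of $\mathcal A$. Let $T$ be an inclusion-minimal subset of these points with $m(T)=\rho(\mathcal A)$.

We prove the following claim by induction on $|U|$. For $U=T$ it gives the bound in (a).

> If $U$ is irredundant, then at most $2|U|$ major cycles lead from $\{p\}$ to a corral that is optimal for $U+p$.

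The case $U=\emptyset$ is trivial. Otherwise choose $a\in U$ minimizing $m(U-a)$.

*The set $U-a$ is irredundant.* This step uses the locality property familiar from LP-type problems [17]. Suppose that $m(U-a-b)=m(U-a)$ for some $b\in U-a$. By the choice of $a$,

$$m(U-a)\le m(U-b)\le m(U-a-b),$$

so all three values are equal. By uniqueness, the minimum-norm point $w$ for $U-a-b+p$ is also the one for $U-a+p$ and the one for $U-b+p$. By (W1), no point of either set is improving at $w$. Their union is $U+p$. Hence $m(U)=m(U-a)$, which contradicts the irredundancy of $U$.

*Two more cycles suffice.* By induction we reach a corral that is optimal for $U-a+p$. Since $m(U)<m(U-a)$, the point $a$ is improving there. Insert it.

From now on the norm is less than $m(U-a)$, and therefore less than $m(U-b)$ for every $b\in U$. So every subsequent corral inside $U+p$ contains all of $U$.

If the new corral is not optimal for $U+p$, then the only possible improving point in $U+p$ is $p$. Insert it. The resulting corral contains both $U$ and $p$, so it equals $U+p$ and is optimal for that set. This proves the claim.

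For rational input, the optimum and the numbers $m(U)^2$ can be computed exactly in polynomial time, because they come from convex quadratic programs [14]. The Carathéodory representation is found by linear programming. The set $T$ and the insertion order then take $O(D^2)$ evaluations of $m$. ∎

### Part (b)

We adapt the argument of Kalai and Kleitman [12] and its monotone form [11]. Define the nondecreasing function

$$\varphi(0)=0,\qquad \varphi(k)=\varphi(k-1)+2\varphi(\lfloor k/2\rfloor)+1 .$$

We prove the following claim by induction on $k$.

> Let $C\subseteq G\subseteq\mathcal A$ with $|G\setminus C|\le k$. From any corral in $G$, at most $\varphi(k)$ insertions of points of $G$ lead to a corral that is optimal for $G$ or omits a point of $C$.

If $k=0$, a corral containing $C$ equals $G$ and is optimal for it.

Let $k\ge1$ and $k'=\lfloor k/2\rfloor$. Let $R$ be the set of points of $G\setminus C$ that are omitted by some corral reachable with at most $\varphi(k')$ insertions from $G$.

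If $|R|\le k'$, apply the induction hypothesis with $G\setminus R$ in place of $C$. The resulting corral is optimal for $G$ or omits a point of $G\setminus R$. By the definition of $R$, such a point lies in $C$.

If $|R|>k'$, choose $a\in R$ minimizing $\rho(G-a)$. Carry out the following steps, stopping as soon as the conclusion of the claim holds.

1. Reach a corral that omits $a$, using at most $\varphi(k')$ insertions.
2. Apply the induction hypothesis to $C\subseteq G-a$. After at most $\varphi(k-1)$ insertions, we have a corral that is optimal for $G-a$.
3. Insert $a$, which is improving. The norm is now less than $\rho(G-b)$ for every $b\in R$. So all subsequent corrals in $G$ contain $R$.
4. Apply the induction hypothesis to $C\cup R\subseteq G$. Since $|G\setminus(C\cup R)|\le k'$, this takes at most $\varphi(k')$ insertions.

The last corral contains $R$, so it is optimal for $G$ or omits a point of $C$. This proves the claim.

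Summing the recurrence gives $\varphi(k)\le k\,(2\varphi(\lfloor k/2\rfloor)+1)$. For $k\ge1$ it follows that $\varphi(k)+1\le2k\,(\varphi(\lfloor k/2\rfloor)+1)$, and hence $\varphi(k)\le(2k)^{\log_2(2k)}$.

Finally, take $C=\emptyset$, and let $G$ be the union of the starting corral and a corral that is optimal for $\mathcal A$. Then $|G|\le2D+2$, and (b) follows. ∎
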